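\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{times}
\usepackage{algorithm,algpseudocode}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newcommand{\cost}{{\rm cost}}
\newcommand{\Search}{{\rm Search}}
\newcommand{\Ex}{{\bf E}}

\title{A Tight Doubly Logarithmic Integrality Gap Bound for\\ Directed Steiner Tree in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the cut-based LP relaxation for directed Steiner tree has integrality gap $\Theta(\log\log n)$ in planar digraphs with $n$ nodes. The best previous upper bound was $O(\log^2 k)$, where $k$ is the number of terminals, and a constant gap had not been ruled out. Our upper bound comes with a randomized polynomial-time rounding algorithm. It uses planar duality to make an arbitrary instance behave like a quasi-bipartite one and then finishes with a primal-dual procedure. Our lower bound holds even if the root and all terminals lie on one face.
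\end{abstract}

\section{Introduction}

The input to the {\em directed Steiner tree} (DST) problem consists of a digraph $G=(V,E)$ with edge costs $c_e\ge 0$, a root $r$, and a set of {\em terminals} $X\subseteq V-r$. All other nodes are {\em Steiner nodes}. A feasible solution is a set of edges containing a directed path from $r$ to each terminal, and $OPT_G$ is the least cost of such a set. We write $n=|V|$ and $k=|X|$.

DST has a polynomial-time $O(k^\epsilon)$-approximation for each fixed $\epsilon>0$~\cite{charikar} and a quasi-polynomial-time $O(\log^2k/\log\log k)$-approximation~\cite{gn,gll}. Recent preprints rule out a polylogarithmic ratio in polynomial time under complexity assumptions such as ${\rm FPT}\ne{\rm W[1]}$~\cite{hard1,hard2}. It is therefore natural to ask which graph classes allow better guarantees, and whether these can be obtained from the standard linear programming (LP) relaxation. With $\delta^{\rm in}(S)$ denoting the edges that enter $S$, this relaxation is
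\begin{alignat}{2}
\min\quad & \sum_{e\in E}c_ex_e \tag{\bf DST-Primal}\label{lp}\\
\text{s.t.}\quad & x(\delta^{\rm in}(S))\ge 1 &\quad& \forall~S\subseteq V-r,~S\cap X\neq\emptyset \notag\\
& x\ge 0.\notag
\end{alignat}
Its optimum value is $OPT_{LP}$, and the {\em integrality gap} of an instance is $OPT_G/OPT_{LP}$.

The gap is $1$ when there are no Steiner nodes~\cite{edmonds}. In general it can be $\Omega(\sqrt k)$~\cite{zk} and $n^{\Omega(1)}$~\cite{ll}. Friggstad, K\"onemann and Shadravan~\cite{fks} showed that it is $\Theta(\log k)$ in {\em quasi-bipartite} instances, where no two Steiner nodes are adjacent. They grow moats around the terminals and use the quasi-bipartite structure to control how the moats overlap.

The other much studied restriction is planarity. Demaine, Hajiaghayi and Klein~\cite{dhk} rounded {\em non-crossing} flows with a constant loss, but that condition is not convex and is not implied by \eqref{lp}. Friggstad and Mousavi proved a constant gap for instances that are both planar and quasi-bipartite~\cite{fm1}. They also gave an $O(\log k)$-approximation for all planar instances, which uses separators instead of the LP~\cite{fm2}. Chekuri, Jain, Kulkarni, Zheng and Zhu~\cite{cjkzz} adapted the separator method to bound the planar gap by $O(\log^2k)$, and remarked that this is unlikely to be tight. To our knowledge, no super-constant lower bound was known.

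\subsection{Our contributions}

We determine the planar integrality gap, as a function of $n$, up to a constant factor.

\begin{theorem}\label{thm:upper}
The integrality gap of \eqref{lp} in planar digraphs is $O(\log\log n)$. A solution of expected cost $O(\log\log n)\cdot OPT_{LP}$ can be found in randomized polynomial time.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every sufficiently large $n$, there is a planar instance with at most $n$ nodes whose integrality gap is $\Omega(\log\log n)$. Its root and terminals all lie on the outer face.
\end{theorem}

The upper bound is in terms of $n$. In terms of $k$ alone, the gap is now known to lie between $\Omega(\log\log k)$ and $O(\log^2k)$. As an approximation guarantee, Theorem~\ref{thm:upper} is exponentially better than that of~\cite{fm2} when $k=n^{\Omega(1)}$. Nothing is lost for small $k$, since instances with $k\le\log n$ can be solved exactly in polynomial time by dynamic programming over subsets of terminals.

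Agarwal and Charikar~\cite{ac} showed that the integrality gap of \eqref{lp} also measures how much multicast throughput can be gained by network coding. By their correspondence, the largest coding advantage in directed planar networks is $\Theta(\log\log n)$.

We prove Theorem~\ref{thm:upper} by repeatedly improving a feasible solution. The current solution is used to cut the plane open into a disk. Inside the disk we buy a cheap set of paths whose faces each carry very little of any terminal's flow. This lets us discard a constant fraction of the current solution. To reconnect what is left, we buy a second such set of paths and run a moat growing procedure, in which the faces play the role that single Steiner nodes play in quasi-bipartite graphs.

\section{The integrality gap bound}

\subsection{Preliminaries and definitions}

We assume that $X\neq\emptyset$, that $r$ reaches every node, and that there are no loops and no two edges with the same tail and head. Thus $|E|=O(n)$. We subdivide each edge and put its cost on the first half. This preserves $OPT_G$ and $OPT_{LP}$, increases $n$ by a constant factor, and ensures that
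\begin{equation}\label{eq:indeg}
\text{the head of every edge of positive cost has indegree one.}
\end{equation}
Fix an embedding of $G$ in the sphere. Paths and walks in digraphs are directed unless stated otherwise. The words {\em connected}, {\em component} and {\em adjacent} ignore directions. We identify an edge set with the subgraph that it forms. Let $\cost(F)=\sum_{e\in F}c_e$ for $F\subseteq E$, and $\cost(x)=\sum_ec_ex_e$ for a vector $x$.

\begin{definition}
A vector $x\ge0$ {\em serves} a node $w$ if there is a unit $r,w$-flow $f\le x$. A random path is {\em $\epsilon$-thin} for a connected subgraph $H$ if it meets each open face of $H$ with probability at most $\epsilon$.
\end{definition}

By the max-flow min-cut theorem, $x$ is feasible for \eqref{lp} exactly when it serves every terminal.

\subsection{High-level approach}

One round of our algorithm accomplishes the following.

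\begin{lemma}\label{lem:improve}
Given a feasible solution $T$ and a feasible LP solution $x$, we can sample in polynomial time a feasible solution $T'$ with
\[\Ex[\cost(T')]\le\tfrac34\,\cost(T)+O(\log\log n)\cdot\cost(x).\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $x$ be optimal for \eqref{lp}. Start from the union of shortest paths to the terminals, which costs at most $k\cdot OPT_{LP}$. After $\lceil\log_{4/3}k\rceil$ applications of Lemma~\ref{lem:improve}, the expected cost is at most
\[OPT_{LP}+O(\log\log n)\cdot OPT_{LP}\cdot\sum_{i\ge0}(3/4)^i=O(\log\log n)\cdot OPT_{LP}.\qedhere\]
\end{proof}

Lemma~\ref{lem:improve} rests on three lemmas, proved in Sections~\ref{sec:thin}, \ref{sec:drop} and~\ref{sec:moat}. The first makes all flows thin at once. It is the only source of the factor $\log\log n$.

\begin{lemma}\label{lem:thin}
Let $K$ be a connected subgraph containing $r$, let $x\ge0$, and let $0<\epsilon<1$. We can sample in polynomial time a set $F\subseteq E$ with $\Pr[e\in F]\le O(\log\log n)\cdot x_e/\epsilon$ for all $e$, such that every outcome has the following properties.
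\begin{enumerate}
\item[(a)] Every node of $F$ can be reached from $V(K)$ along edges of $F$.
\item[(b)] For each $w\in V(K)$ served by $x$, we can explicitly compute the distribution of a random $r,w$-path $P_w$ that is $\epsilon$-thin for $K\cup F$ and has $\Pr[e\in P_w]\le x_e$ for all $e\notin F$.
\end{enumerate}
\end{lemma}

The second discards part of the current solution. The subgraph that remains is connected, but its nodes may be reachable from $r$ only fractionally.

\begin{lemma}\label{lem:drop}
Given $T$ and $x$ as in Lemma~\ref{lem:improve}, we can sample in polynomial time a set $B\subseteq E$, a connected subgraph $K$ with $E(K)\subseteq B$ and $X\cup\{r\}\subseteq V(K)$, and a vector $x'$ that serves every node of $K$. They satisfy $x'_e=O(x_e)$ for all $e\notin B$ and
\[\Ex[\cost(B)]\le\tfrac34\,\cost(T)+O(\log\log n)\cdot\cost(x).\]
\end{lemma}

The third rounds thin flows with a constant loss. It holds for any non-negative costs.

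\begin{lemma}\label{lem:moat}
Let $r\in W\subseteq V$. Suppose that each $w\in W$ has a random $r,w$-walk $P_w$ that uses each edge $e$ of positive cost with probability at most $x_e$, and meets each component of $G-W$ with probability at most $1/12$. Then we can find in polynomial time a set of edges of cost at most $8\,\cost(x)$ in which $r$ reaches all of $W$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:improve}]
Obtain $B,K,x'$ from Lemma~\ref{lem:drop}. Apply Lemma~\ref{lem:thin} to $K$ and $x'$ with $\epsilon=1/12$. This gives a set $F$ with $\Ex[\cost(F-B)]=O(\log\log n)\cdot\cost(x)$, and a random path to each node of $K$. Let $W$ be the node set of $K\cup F$. By (a), extending these paths along edges of $F$ gives a random walk to each remaining node of $W$.

Each component of $G-W$ lies in one open face of $K\cup F$. So once the costs of $B\cup F$ are set to zero, Lemma~\ref{lem:moat} applies to $W$ and $x'$. It returns a feasible solution $T'$ with $\cost(T'-(B\cup F))=O(\cost(x))$. Adding $\cost(B)+\cost(F-B)$ gives the bound.
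\end{proof}

\section{A planar duality proof of Lemma \ref{lem:thin}}\label{sec:thin}

\subsection{A stable binary search}

We begin with a tool for arbitrary digraphs. It is a rounding procedure for cuts between linearly ordered terminals, a problem studied in~\cite{ejtt}. The task of choosing an index that rarely changes under small perturbations is akin to the interior point and threshold monitoring problems in differential privacy~\cite{bnsv,clnss}, and these guided our approach.

\begin{proposition}\label{prop:chain}
Let $D$ be a digraph with arc lengths $\ell\ge0$ and distances $d$. Let $b_1,\dots,b_m$ be nodes, not necessarily distinct, and let $\Delta>0$. We can sample in polynomial time a set $C$ of arcs of positive length, with $\Pr[a\in C]\le O(\log\log(m+4))\cdot\ell_a/\Delta$ for each arc $a$, such that the following always holds. If $b_i$ reaches $v$ in $D-C$, then $d(b_{i'},v)\le\Delta$ for some $i'\ge i$.
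\end{proposition}

\begin{algorithm}[ht]
\caption{~\bf $\Search(p)$}\label{alg:search}
\begin{algorithmic}[1]
\State $\alpha\gets0$, $\beta\gets2^h$
\For{$j=1,\dots,h+1$}
\State {\bf if} $p(\beta)\le w_j$ {\bf then return} $\beta$ \label{step:right}
\State {\bf if} $p(\alpha)\ge-w_j$ {\bf or} $\beta=\alpha+1$ {\bf then return} $\alpha$ \label{step:left}
\State $\gamma\gets(\alpha+\beta)/2$
\State {\bf if} $p(\gamma)\le0$ {\bf then} $\alpha\gets\gamma$ {\bf else} $\beta\gets\gamma$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{proof}
Let $h$ be the least integer with $2^h>m$, and let $L=\lceil\log_2(h+1)\rceil$. For $1\le j\le h+1$, let $\nu(j)$ be the exponent of the largest power of two dividing $j$, and put $w_j=1+\nu(j)/L\in[1,2]$. A {\em profile} is a non-decreasing function $p:\{0,\dots,2^h\}\to[-\infty,\infty]$ with $p(0)=-\infty$ and $p(2^h)=\infty$. We claim that Algorithm~\ref{alg:search} has three properties on profiles.
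\begin{enumerate}
\item[(S1)] If $\Search(p)=i$, then $p(i)\le2$ and $p(i+1)\ge-2$.
\item[(S2)] If $p'\le p$, then $\Search(p')\ge\Search(p)$.
\item[(S3)] As $s$ ranges over an interval of length one, $\Search(p-s)$ takes $O(L)$ values.
\end{enumerate}

Property (S1) follows from the return conditions and the invariant $p(\alpha)\le0<p(\beta)$.

For (S2), order the four possible actions of a round as follows: return $\alpha$, keep the lower half, keep the upper half, return $\beta$. An action that is later in this order cannot lead to a smaller output. In the first round in which the two runs act differently, the run on $p'$ takes the later action.

For (S3), we may translate $p$ so that $s\in[-\frac12,\frac12]$. Let $[\alpha_j,\beta_j]$ be the interval in round $j$ of the run on $p$ with Steps~\ref{step:right} and~\ref{step:left} omitted. Let $j^*\le h$ be the first round of that run whose midpoint $\gamma$ has $|p(\gamma)|\le\frac12$, or let $j^*=h+1$ if there is none. The run on $p-s$ has the interval $[\alpha_j,\beta_j]$ in every round $j\le j^*$ that it reaches. If it reaches round $j^*+1$ then it stops there, because $\gamma$ is an endpoint and $|p(\gamma)-s|\le1$. Hence the runs that reach round $j^*$ have at most three different outputs.

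We next count the rounds $j<j^*$ in which some run returns in Step~\ref{step:right}. Put $q_j=p(\beta_j)-w_j$, and call $j$ a {\em record} if $q_j<q_{j'}$ for all $j'<j$. If the run on $p-s$ returns $\beta_j$ in round $j$, then $q_j\le s<q_{j'}$ for all $j'<j$. So all such rounds are records, and all but the last have $q_j\in[-\frac12,\frac12]$. The records with $q_j$ in this range are consecutive among all records, and they have $p(\beta_j)\in[\frac12,\frac52]$. Consider two consecutive ones $j<j'$, and recall that $p(\beta_j)$ is non-increasing in $j$.
\begin{itemize}
\item If $\nu(j')>\nu(j)$, then $q_{j'}\le q_j-1/L$. This happens at most $L$ times.
\item If $\nu(j')<\nu(j)$, then $q_{j'}<q_j$ gives $p(\beta_{j'})\le p(\beta_j)-1/L$. This happens at most $2L$ times.
\item If $\nu(j')=\nu(j)$, then some $j''$ strictly between them has $\nu(j'')>\nu(j)$ and hence $q_{j''}<q_j$. There would then be a record between $j$ and $j'$, so this case does not occur.
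\end{itemize}
Thus Step~\ref{step:right} contributes $O(L)$ outputs. The same argument, applied to $-p(\alpha_j)-w_j$ and $-s$, handles Step~\ref{step:left}. This proves (S3).

Now scale the lengths so that $\Delta=6$. Give each node $v$ the profile with $p_v(i)=\min\{d(b_{i'},v):i\le i'\le m\}$ for $i\ge1$, where $\min\emptyset=\infty$. Choose one $s\in[3,4]$ uniformly at random, and label $v$ by $\lambda(v)=\Search(p_v-s)$. Let $C$ consist of the arcs $uv$ with $\lambda(v)<\lambda(u)$.

For an arc $uv$ of length $\ell$ we have $p_v\le p_u+\ell$, so $\lambda(v)\ge\Search(p_u-(s-\ell))$ by (S2). In particular, arcs of length zero are never in $C$. In general, $uv\in C$ only if the non-decreasing function $s'\mapsto\Search(p_u-s')$ jumps in $[s-\ell,s]$. For $\ell\le1$, this has probability $O(L)\cdot\ell$ by (S3). For $\ell>1$ the bound is trivial.

Finally, (S1) gives $p_v(\lambda(v)+1)\ge1$ for every $v$, so $\lambda(b_i)\ge i$. If $b_i$ reaches $v$ in $D-C$, then $\lambda(v)\ge i$, and (S1) gives $p_v(i)\le p_v(\lambda(v))\le6$.
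\end{proof}

\subsection{Cutting the dual graph}

Let $K_0$ be an undirected spanning tree of $K$. Write ${\rm left}(e)$ and ${\rm right}(e)$ for the faces of $G$ on the two sides of an edge $e$. We define a planar digraph $D$ whose nodes are the faces of $G$. Each edge $e\notin K_0$ contributes a {\em forward} arc from ${\rm left}(e)$ to ${\rm right}(e)$ of length $x_e$, and a {\em backward} arc in the opposite direction of length $0$. Let $d$ denote distance in $D$.

A {\em boundary face} is a face of $G$ incident with a node of $K$. Contracting $K_0$ to a single node preserves the faces of $G$. Let $b_1,\dots,b_m$ list the boundary faces, with repetitions, in their cyclic order around the contracted node. Then $m=O(n)$, and $b_1,\dots,b_m$ appear in this order around one face of $D$.

Apply Proposition~\ref{prop:chain} four times with $\Delta=\epsilon/2$: to $D$ and to its reverse, each with the list $b_1,\dots,b_m$ and with the reversed list. Let $C$ be the union of the four sets. It contains only forward arcs, so we also regard it as a subset of $E-K_0$. Let $F$ consist of the edges of $C$ whose tails can be reached from $V(K)$ along edges of $C$. Then $F$ satisfies the probability bound and property (a) of Lemma~\ref{lem:thin}. Let $D_F$ be $D$ without the forward arcs of $F$.

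\begin{proposition}\label{prop:boundary}
If $b_i$ reaches $b_j$ in $D_F$, then $d(b_i,b_j)\le\epsilon$.
\end{proposition}

\begin{proof}
We first show that $b_i$ reaches $b_j$ in $D-C$. Let $\chi(v)=0$ if $b_i$ reaches $v$ in $D-C$, and $\chi(v)=1$ otherwise. Suppose that $\chi(b_j)=1$. The values $\chi({\rm right}(e))-\chi({\rm left}(e))$ form a circulation in $G/K_0$. It is $\{0,1\}$-valued because no backward arc was removed, and its support lies in $C$. Decompose it into simple directed cycles. Up to an additive constant, $\chi(v)$ is the number of these cycles that have $v$ on their right side. So one of them has $b_i$ on its left side and $b_j$ on its right side. Both faces are incident with the contracted node, so this cycle passes through that node, and hence lies in $F$. Every $b_i,b_j$-path in $D$ uses a forward arc of this cycle, which contradicts the hypothesis.

Now suppose that $i>j$; the case $i<j$ is symmetric and the case $i=j$ is trivial. Two of the four applications of Proposition~\ref{prop:chain} give indices $i'\ge i$ and $j'\le j$, a $b_{i'},b_j$-path, and a $b_i,b_{j'}$-path, each of length at most $\epsilon/2$. The positions $j'\le j<i\le i'$ lie in this order around a face of $D$, so the paths share a node. Following the second path up to that node and the first path from there gives $d(b_i,b_j)\le\epsilon$.
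\end{proof}

\subsection{Rerouting the flows}

It remains to prove (b). We use the classical description of planar flows by face potentials~\cite{hassin}. For a real function $\phi$ on the faces, put $\nabla\phi(e)=\phi({\rm right}(e))-\phi({\rm left}(e))$. The vectors $\nabla\phi$ are exactly the signed circulations of $G$.

Let $w\in V(K)$, and let $f\le x$ be a unit $r,w$-flow. Let $g$ be the signed unit flow from $r$ to $w$ along the tree $K_0$. Then $f=g+\nabla\phi$ for some $\phi$. Since $0\le\nabla\phi(e)\le x_e$ for $e\notin K_0$, we have $\phi(v)\le\phi(u)+d(u,v)$ for all faces $u,v$. With $d_F$ denoting distance in $D_F$, define
\[\psi(v)=\min\Big\{\max_u\phi(u),~\min_b\big(\phi(b)+\min\{\epsilon,d_F(b,v)\}\big)\Big\},\]
where $b$ ranges over the boundary faces that reach $v$ in $D_F$. By the triangle inequality,
\begin{equation}\label{eq:lip}
\psi(v)\le\psi(u)+\min\{\epsilon,d_F(u,v)\}\quad\text{whenever $u$ reaches $v$ in $D_F$.}
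\end{equation}
If $v$ is a boundary face, then Proposition~\ref{prop:boundary} shows that the term for each $b$ is at least $\phi(b)+d(b,v)\ge\phi(v)$. The term for $b=v$ equals $\phi(v)$. So $\psi=\phi$ on boundary faces.

Let $f'=g+\nabla\psi$. Both sides of an edge of $K_0$ are boundary faces, so $f'=f$ on $K_0$. Applying \eqref{eq:lip} to the backward and forward arcs of the other edges, we find that $f'\ge0$ and that $f'_e\le x_e$ for all $e\notin F$.

Choose $\theta\in[0,1)$ uniformly, and let $f^\theta=g+\nabla\lfloor\psi+\theta\rfloor$. Each $f^\theta_e$ is $\lfloor f'_e\rfloor$ or $\lceil f'_e\rceil$ and has expectation $f'_e$. So $f^\theta$ is a non-negative integral unit $r,w$-flow, and it takes only $O(n)$ different values as $\theta$ varies. Let $P_w$ be an $r,w$-path in its support. Then $\Pr[e\in P_w]\le f'_e\le x_e$ for $e\notin F$.

Finally, consider an open face $R$ of $K\cup F$. The faces of $G$ inside $R$ all reach one another in $D_F$, so by \eqref{eq:lip} their $\psi$-values lie in an interval of length $\epsilon$. With probability at least $1-\epsilon$, the function $\lfloor\psi+\theta\rfloor$ is constant on them. In that case $f^\theta$ vanishes on all edges inside $R$, and $P_w$ avoids $R$. This proves Lemma~\ref{lem:thin}.

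\section{A decomposition proof of Lemma \ref{lem:drop}}\label{sec:drop}

We use the padded decomposition theorem of Klein, Plotkin and Rao in the following form.

\begin{proposition}[\cite{kpr}; see also \cite{aggnt}]\label{prop:kpr}
There is an integer constant $\Delta$ with the following property. The nodes of any undirected planar graph can be randomly partitioned in polynomial time so that nodes in the same part are at most $\Delta$ edges apart in the whole graph, and each node lies in the same part as all of its neighbours with probability at least $1/2$.
\end{proposition}

\subsection{The construction}

Let $\epsilon=1/(8\Delta+5)$. We may assume that $T$ is an arborescence. Apply Lemma~\ref{lem:thin} to the subgraph $T$, with $x$ and $\epsilon$, to obtain $F$ and random paths $P_t$ for $t\in X$. Let $H=T\cup F$. By (a), we can extend $T$ to a spanning arborescence $T^+$ of $H$. For a set of nodes or a path $Q$, define
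\[\mu(Q)=\max_{t\in X}\Pr[P_t\text{ meets }Q].\]
This function is monotone and subadditive.

We {\em mark} nodes of $T^+$ from the top down, starting by marking $r$. For $v\ne r$, let $Q_v$ be the path in $T^+$ that starts just below the nearest marked proper ancestor of $v$ and ends at $v$. Mark $v$ if $\mu(Q_v)\ge\epsilon$. The {\em level} of a node is its number of marked proper ancestors, so all nodes of $Q_v$ have the same level. Choose a parity such that the edges of $T$ whose heads have a level of that parity cost at least $\cost(T)/2$. Call the nodes whose level has that parity {\em loose}.

\begin{definition}
A node $v$ of $H$ is an {\em anchor} if $\mu(\{v\})\ge\epsilon$, or if $v$ is marked and not loose. A {\em cell} is a component of the forest obtained from $T^+$ by deleting all anchors.
\end{definition}

The root and the terminals are anchors. Moreover,
\begin{equation}\label{eq:cell}
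\mu(Q)\le3\epsilon\quad\text{for every directed path $Q$ in a cell.}
\end{equation}
To see this, note that consecutive marked nodes on a path have levels of opposite parity, so $Q$ contains at most one marked node $v$. As $v$ is not an anchor, $\mu(\{v\})<\epsilon$. The rest of $Q$ consists of at most two subpaths, each contained in $Q_u$ for an unmarked node $u$.

Let $\Gamma$ be the bipartite multigraph whose nodes are the cells and the faces of $H$, with one edge for each corner of a face at a node of a cell. It is planar, since it arises by placing a node in each face and contracting the cells. Partition $\Gamma$ using Proposition~\ref{prop:kpr}, and {\em select} each cell that lies in the same part as all of its neighbours. Let $Y$ be the set of nodes in selected cells. The output is as follows.
\begin{itemize}
\item $B$ consists of all edges of $H$, except the edges of $T-F$ whose head is a loose node of $Y$.
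\item $K$ is the component of $H-Y$ that contains $r$. Thus $E(K)\subseteq B$.
\item $x'_e=1$ for $e\in B$, and $x'_e=x_e/\epsilon$ for $e\notin B$.
\end{itemize}

\subsection{Analysis}

\noindent{\bf The cost of $B$.}
Condition on $F$, and consider an edge $e\in T-F$ of positive cost with a loose head $v$. If $v$ is an anchor then $\mu(\{v\})\ge\epsilon$, and \eqref{eq:indeg} gives $x_e\ge\epsilon$. Such edges cost at most $\cost(x)/\epsilon$ in total. If $v$ is not an anchor, then $e\notin B$ with probability at least $1/2$. Therefore
\[\Ex[\cost(B)\mid F]\le\cost(T)+\cost(F)-\frac12\Big(\frac{\cost(T)}2-\cost(F)-\frac{\cost(x)}\epsilon\Big).\]
The bound in Lemma~\ref{lem:drop} follows because $\Ex[\cost(F)]=O(\log\log n)\cdot\cost(x)$.

\medskip\noindent{\bf The vector $x'$ serves every node of $K$.}
Each anchor $w$ is the end of a path $Q$ with edges in $B$ and $\mu(Q)\ge\epsilon$. This is either the one-node path $w$, or the path $Q_w$ when $w$ is marked and not loose. The same holds for any other node $w$ of $K$: its cell is not selected, so the path in $T^+$ from its nearest anchor ancestor lies in $B$.

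Choose $t$ with $\Pr[P_t\text{ meets }Q]\ge\epsilon$, and condition on this event. Follow $P_t$ until it first meets $Q$, and then follow $Q$ to $w$. Since $F\subseteq B$, the resulting random path uses each $e\notin B$ with probability at most $x_e/\epsilon$. Its expectation is a unit $r,w$-flow bounded by $x'$.

\medskip\noindent{\bf The subgraph $K$ contains every terminal.}
Suppose that $t\in X$ is not in $K$. The edges of $H$ with exactly one end in $K$ separate $r$ from $t$, and their other ends lie in $Y$. By planar duality, some simple closed curve separates $r$ from $t$ and meets $H$ only by crossing such edges. Slide each crossing point along its edge to the end in $Y$. We get a closed curve that meets $H$ only in $Y$. It has nonzero winding number in the annulus obtained by removing $r$ and $t$ from the sphere.

Represent each edge of $\Gamma$ by a curve in this annulus. The curve starts at a fixed interior point of the face, runs inside the face to the corner, and then follows the tree path to the top node of the cell. By thinness and \eqref{eq:cell}, the path $P_t$ meets any one such curve with probability at most $4\epsilon$.

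Faces of $H$ are open disks and cells are trees. So our closed curve is homotopic in the annulus to the curve of a closed walk in $\Gamma$ that visits only faces and selected cells. This walk stays within one part of the partition. Fix a node $z$ on it, and join $z$ to each node of the walk by a fixed path of $\Gamma$ with at most $\Delta$ edges. Each step $uv$ of the walk then gives a closed walk from $z$ to $u$ to $v$ to $z$ with at most $2\Delta+1$ edges. The winding numbers of these short walks add up to that of the original walk, so one of them is nonzero. The curve of that short walk meets every $r,t$-path. Hence $1\le(2\Delta+1)\cdot4\epsilon<1$, a contradiction. This proves Lemma~\ref{lem:drop}.

\section{A primal-dual proof of Lemma \ref{lem:moat}}\label{sec:moat}

Our procedure combines Edmonds' algorithm~\cite{edmonds} with shortest-path moats that may overlap outside the current components, as in~\cite{fks}. The dual values need not be feasible. Instead, we compare them directly with $x$ after discarding the payments made where many moats can overlap. Euler's formula is used in a similar way in~\cite{dhk,fm1}, and the idea of letting an edge be paid for twice appears in~\cite{fm1}.

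\subsection{Algorithm and invariants}

In this section, $d(u,v)$ is the least cost of a $u,v$-path in $G$. Algorithm~\ref{alg:moat} maintains a node set $U\supseteq W$ and an auxiliary digraph $A$ on $U$. An {\em active set} is a strongly connected component of $A$, other than $\{r\}$, that no arc of $A$ enters. Thus an active set contains every node that reaches it in $A$. Each active set $S$ has a variable $y_S$, which starts at $0$ and grows at unit rate while $S$ is active. We put
\[\rho_w=\sum_{S\ni w}y_S,\qquad\sigma_S(v)=\max_{w\in S}\big(\rho_w-d(v,w)\big),\qquad M_S=\{v\in V:\sigma_S(v)\ge0\},\]
where the sum is over all sets that have been active so far. We call $M_S$ the {\em moat} of $S$.

\begin{algorithm}[ht]
\caption{~\bf Moat Growing Procedure}\label{alg:moat}
\begin{algorithmic}[1]
\State $U\gets W$, and $A$ has no arcs
\While{there is an active set}
\State Raise the variables of all active sets until some moat $M_S$ contains a node of $U-S$
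\State Choose $w\in S$ and a $u,w$-path $Q$ of cost at most $\rho_w$ with $V(Q)\cap(U-S)=\{u\}$ \label{step:path}
\If{$u$ and $S$ lie in different components of $A$} \Comment{a {\em merge}}
\State Buy $Q$
\State Add each node of $V(Q)-U$ to $U$, and add the edge of $Q$ entering it to $A$ \label{step:new}
\EndIf
\State Add the arc $uw$ to $A$, and call it a {\em link} with path $Q$
\EndWhile
\State Find a spanning $r$-arborescence of $A$ that enters each formerly active set exactly once \label{step:arb}
\State Buy the paths of the links in this arborescence
\end{algorithmic}
\end{algorithm}

The path in Step~\ref{step:path} exists. Take a shortest path from the node of $M_S\cap(U-S)$ to a maximizer $w$ in the definition of $\sigma_S$, and let $u$ be its last node in $U-S$. The following invariants hold between iterations.
\begin{enumerate}
\item Each component of $A$ contains exactly one strongly connected component that no arc enters, and this is $\{r\}$ or an active set.
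\item Each component of $A$ induces a connected subgraph of $G$.
\item Every node of $U$ is reachable from $W$ in $A$. In particular, every active set meets $W$.
\item The sets that have been active are strongly connected in $A$. If two of them intersect, the later one contains the earlier one.
\end{enumerate}

\subsection{Invariant analysis}

\begin{proposition}\label{prop:primal}
Algorithm~\ref{alg:moat} maintains Invariants 1--4 and runs in polynomial time. The bought edges connect $r$ to all of $W$ and cost at most $2\sum_Sy_S$.
\end{proposition}

\begin{proof}
In an iteration without a merge, $S$ already reaches $u$ by Invariant 1, so the new link replaces $S$ by a larger active set. A merge unites two components and the new nodes of $Q$ into one component, and $S$ ceases to be active. This gives Invariants 1 and 2. Invariant 3 is preserved by Step~\ref{step:new}, and Invariant 4 holds because arcs are never removed. Every iteration unites components or strongly connected components, so there are $O(n)$ iterations.

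When the loop ends, $r$ reaches all of $U$ in $A$. The arborescence of Step~\ref{step:arb} is then found from Invariant 4 as in Edmonds' algorithm. We contract the maximal sets, choose an arborescence, and recurse in each set from the node where it is entered. Every arc of the result is a bought edge or a link with a bought path, so the output connects $r$ to $W$.

The path of a link $uw$ costs at most the value of $\rho_w$ when the link was added. By Invariant 4, the link enters every set that contributed to this value. So the paths bought in the last step cost at most $\sum_Sy_S$.

A path bought in a merge at time $\tau$ costs at most $\rho_w\le\tau$, since active sets are disjoint. Let $a(\tau)$ be the number of active sets at time $\tau$. It drops by one at each merge, does not otherwise change, and ends at $0$. Hence the merge times add up to $\int a(\tau)\,d\tau=\sum_Sy_S$.
\end{proof}

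\subsection{Charging the moats to $x$}

A {\em piece} is a component of $G-U$. It is {\em shared} if it is adjacent in $G$ to at least three components of $A$. An edge is {\em private} if its head is not in a shared piece. These notions change as the algorithm runs. An active set $S$ {\em pays for} an edge $e$ with head $v$ if $0\le\sigma_S(v)<c_e$.

We consider payments only while the variables are growing, when $M_S\cap U=S$ for every active set $S$. A shortest path from $v\in M_S$ to a maximizer in the definition of $\sigma_S(v)$ stays inside $M_S$, so its first node in $U$ belongs to $S$. Thus
\begin{equation}\label{eq:adj}
\text{every node of $M_S$ lies in $S$ or in a piece adjacent to $S$.}
\end{equation}

\begin{proposition}\label{prop:rate}
While $a$ active sets are growing,
\[\sum_{S\text{ active}}x(\{e:\text{$e$ is private and $S$ pays for $e$}\})\ge a/2.\]
\end{proposition}

\begin{proof}
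Let $S$ be active, and let $w\in S\cap W$. The walk $P_w$ starts outside $M_S$ and ends inside it, so it has an edge $uv$ entering $M_S$. Since $0>\sigma_S(u)\ge\sigma_S(v)-c_{uv}$, the set $S$ pays for this edge, and the edge has positive cost. If the edge is not private, then by \eqref{eq:adj} the walk meets one of the shared pieces adjacent to $S$. Say there are $s_S$ of these. Each lies within a component of $G-W$, so the term for $S$ in the sum is at least $1-s_S/12$.

Consider the simple bipartite graph of adjacencies between the $a+1$ components of $A$ and the $p$ shared pieces. By Invariant 2 it is a minor of $G$, so it is planar. If $p\ge1$, its number of edges $m$ satisfies $3p\le m\le2(a+1+p)-4$, which gives $m\le6a$. Distinct active sets lie in distinct components, so $\sum_Ss_S\le6a$, and the claim follows.
\end{proof}

\begin{proposition}\label{prop:twice}
For each edge $e$, the time during which $e$ is private and $S$ pays for $e$, summed over all sets $S$, is at most $2c_e$.
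\end{proposition}

\begin{proof}
Let $v$ be the head of $e$, and consider the first moment at which $e$ is private. Let $Z$ be the piece containing $v$ at that moment, or $Z=\emptyset$ if $v\in U$. At most two components of $A$ contain $v$ or are adjacent to $Z$. Let $U_0$ be their union at that moment. By Invariant 1, there are nodes $z_1,z_2$, possibly equal, that together reach all of $U_0$ in $A$.

When a node of $Z$ later joins $U$, Step~\ref{step:new} gives it an arc from its predecessor on $Q$, which lies in $U_0\cup Z$. By induction, every node of $U\cap(U_0\cup Z)$ is reachable from $z_1$ or $z_2$ in $A$ from then on. By \eqref{eq:adj}, any active set that later pays for $e$ contains such a node, and so it contains $z_1$ or $z_2$.

The active sets containing $z_i$ form an increasing chain, and at most one of them is active at a time. Along this chain $\sigma_S(v)$ never decreases, and it grows at unit rate whenever $S$ pays for $e$. So the chain pays for $e$ for at most $c_e$ units of time.
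\end{proof}

Integrating Proposition~\ref{prop:rate} over time and applying Proposition~\ref{prop:twice} gives $\frac12\sum_Sy_S\le2\,\cost(x)$. By Proposition~\ref{prop:primal}, the output costs at most $8\,\cost(x)$. This proves Lemma~\ref{lem:moat} and completes the proof of Theorem~\ref{thm:upper}.

\section{A matching lower bound}

In the instances for Theorem~\ref{thm:lower}, each terminal can be reached along any of $\Theta(N)$ parallel lanes, so the LP buys an $O(1/N)$ fraction of each lane. The lanes of one level zigzag through those of the next level, so the same fractional purchase serves all levels. We show that any integral choice of lanes must pay a constant fraction of the cost of the whole graph.

\subsection{The construction}

Fix $N\ge3$, and let $h=3^{N-1}-1$, $M=20N$ and $p=\lfloor(N-1)/2\rfloor$. The integers $0,\dots,3^N-1$ are called {\em rows}, and larger rows are drawn higher. A {\em triadic interval} is a set of rows of the form $\{a3^j,\dots,(a+1)3^j-1\}$. For $0\le i\le h$, the {\em lanes of level $i$} are the maximal triadic intervals $I$ with $|I|\le\min I-i+1$. A lane is {\em forward} if $\min I$ is even, and {\em backward} otherwise.

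\begin{proposition}\label{prop:lanes}
The lanes of level $i$ have the following properties.
\begin{enumerate}
\item[(a)] They partition $\{i,\dots,3^N-1\}$, and the lowest one is $\{i\}$. If $i<h$, each other one is a union of lanes of level $i+1$, called its {\em sublanes}.
\item[(b)] They alternate between forward and backward. The highest and lowest sublanes of a lane have the same direction as that lane.
\item[(c)] Each lane $I$ has $\min I-i<5|I|$.
\item[(d)] There are between $N$ and $5N$ lanes. In particular, there are at least $p$ forward lanes other than $\{i\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The defining inequality holds for exactly those single rows that are at least $i$. It passes to triadic subintervals, and it becomes stronger as $i$ grows. This gives (a). Part (b) holds because all lanes have odd size.

The set of all rows violates the inequality. So each lane $I$ lies in a triadic interval $I'$ of size $3|I|$ that violates it, and $\min I-i\le\min I'-i+2|I|<5|I|$. This is (c). It implies that each of the $N$ possible sizes occurs at most five times. Finally, the quantity $\min I-i+1$ equals $1$ for the lowest lane, at most doubles when we pass a lane, and must reach $3^N-i+1\ge2^N$. So there are at least $N$ lanes.
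\end{proof}

We define {\em blocks} and {\em chains} of level $i$ for $i=h,h-1,\dots,0$. A {\em column} of level $i$ has one node, called a {\em port}, for each lane of level $i$, and an edge from each port to the next higher one. A block has a left column and a right column. The {\em entry} of a forward lane is its left port and the {\em exit} is its right port. For a backward lane these roles are reversed.

A chain of level $i$ consists of $M$ blocks of level $i$ placed side by side, with consecutive blocks sharing a column. The top port of its middle column is a terminal. The entries and exits of the chain are the corresponding ports of its two outermost columns. The interior of a block is as follows.
\begin{itemize}
\item A block of level $h$ has an edge from the entry to the exit of each lane $I$. This edge {\em carries} the rows in $I$ and costs $|I|\cdot M^{-h-1}$.
\item A block of level $i<h$ has an edge from the entry to the exit of the lane $\{i\}$. This edge carries the row $i$ and costs $M^{-i-1}$. Above it, between the two columns, lies a chain of level $i+1$ on new nodes. Each other lane $I$, with sublanes $J_1,\dots,J_q$ from top to bottom, receives the {\em connector} edges
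\[{\rm entry}(I)\to{\rm entry}(J_1),\qquad{\rm exit}(J_s)\to{\rm entry}(J_{s+1})~~(1\le s<q),\qquad{\rm exit}(J_q)\to{\rm exit}(I),\]
where the entries and exits of sublanes are those of the inner chain.
\end{itemize}
Column edges and connectors cost nothing. We call the other edges {\em costly}. The graph $G$ is a single chain of level $0$, and $r$ is the bottom port of its leftmost column.

By Proposition~\ref{prop:lanes}(b), a connector between two sublanes joins consecutive ports of one column. The other connectors join two neighbouring columns and preserve the vertical order. Hence $G$ is planar, and the root and all top ports lie on the outer face.

There are $M^{i+1}$ blocks of level $i$. So each row accounts for a total cost of $1$, and $\cost(E)=3^N$. There are at most $2M^{h+1}$ blocks in all, each with at most $10N$ ports in its two columns, so $|V|\le M^{h+2}$.

\subsection{The fractional and integral costs}

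\begin{lemma}\label{lem:frac}
$OPT_{LP}\le3^N/p$.
\end{lemma}

\begin{proof}
Each lane of a block has a {\em route} from its entry to its exit. The route is a single edge, or is obtained recursively by following the connectors and the routes of the sublanes through all blocks of the inner chain. Routes of different lanes share no costly edge.

We claim that, for every chain, there are $p$ walks from $r$ to the entries of its $p$ highest forward lanes that share no costly edge and use no costly edge of that chain. At level $0$ they simply go up the first column. Given such walks for a chain, consider the inner chain of one of its blocks. Extend the walks along their routes through the blocks to the left of that block, and then along connectors to the highest sublanes of their lanes. They now end at the entries of $p$ distinct forward lanes of the inner chain. Moving up its leftmost column takes them to the $p$ highest ones, which proves the claim.

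In the same way, we can extend the walks for a chain to its middle column and up to its terminal. So every cut in \eqref{lp} contains an edge of cost zero or at least $p$ costly edges. Setting $x_e=1/p$ on costly edges and $x_e=1$ on all others is therefore feasible.
\end{proof}

The next proposition shows that the routes have no shortcuts.

\begin{proposition}\label{prop:short}
Let $P$ be a simple path inside a block or chain of level $i$, from a level-$i$ port of lane $I$ to a level-$i$ port of lane $I'$. Then $I'$ is not below $I$. If $I'=I$ and $P$ joins the two outermost columns, then $P$ uses every costly edge of the block or chain that carries rows of $I$.
\end{proposition}

\begin{proof}
We use downward induction on $i$. The statement for a chain follows from the statement for its blocks by splitting $P$ at the level-$i$ ports. For a block of level $h$ it is immediate.

In a block of level $i<h$, assign each entry and exit of the inner chain to the level-$i$ lane that contains its own lane. Connectors and the edge of lane $\{i\}$ preserve the assigned lane. The block's own column edges raise it, and by induction subpaths in the inner chain do not lower it. This proves the first claim.

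In the setting of the second claim, $P$ uses none of the block's own column edges, so it runs from the entry of $I$ to its exit. If $I=\{i\}$, we are done. Otherwise $P$ must descend from $J_1$ to $J_q$. Only connectors lead to a lower sublane, so $P$ uses all connectors of $I$, once each and in order. Between two consecutive connectors it runs inside the inner chain from the entry to the exit of one sublane $J_s$. Applying the induction hypothesis to each $J_s$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:int}
$OPT_G\ge3^N/72$.
\end{lemma}

\begin{proof}
Let $T$ be a feasible solution. Call a block {\em full} if, for one of its lanes $I$, the set $T$ contains all costly edges inside the block that carry rows of $I$.

Consider any chain and a simple path in $T$ from $r$ to its terminal. A final segment of this path stays inside the chain and starts at an outermost column, so it crosses $M/2=10N$ blocks. By Propositions~\ref{prop:lanes}(d) and~\ref{prop:short}, the segment changes lanes fewer than $5N$ times, and every block that it crosses without changing lanes is full. So at least a quarter of the blocks of every chain are full.

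Choose a block $B_h$ of level $h$ uniformly at random, and let $B_i$ be the block of level $i$ containing it. Each $B_i$ is uniform among the blocks of its level. Associate with each row $u$ the edge of $B_{\min\{u,h\}}$ that carries it, and let $R$ be the set of rows whose associated edge is in $T$. The costs were chosen so that $\Ex[|R|]=\cost(T)$.

If $B_i$ is full, then $R$ contains a lane $I$ of level $i$. Let $J$ be the maximal run of consecutive rows of $R$ that contains $I$. Proposition~\ref{prop:lanes}(a) and (c) give $\min J-5|J|<i\le\max J$, so each run $J$ accounts for at most $6|J|$ levels $i$. Hence at most $6|R|$ of the blocks $B_0,\dots,B_h$ are full. Taking expectations gives $6\,\cost(T)\ge(h+1)/4=3^N/12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
By Lemmas~\ref{lem:frac} and~\ref{lem:int}, the integrality gap is at least $p/72=\Omega(N)$. Take the largest $N$ with $(20N)^{3^{N-1}+1}\le n$. Then $G$ has at most $n$ nodes, and $N=\Omega(\log\log n)$.
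\end{proof}

\section{Conclusion}

The integrality gap of \eqref{lp} in planar digraphs is $\Theta(\log\log n)$. In particular, the constant bound for planar quasi-bipartite instances~\cite{fm1} does not extend to all planar instances. The lower bound is a limitation of this relaxation and does not imply hardness of approximation, since instances with the root and all terminals on one face can be solved exactly~\cite{emv}.

We leave two questions open. The first is whether the gap is $O(\log\log k)$. Our proof depends on $n$ only through the number of boundary faces in Section~\ref{sec:thin}, and we do not know how to bound this number in terms of $k$. The second is whether Theorem~\ref{thm:upper} holds for graphs excluding a fixed minor. The proof of Lemma~\ref{lem:moat} carries over with different constants, as it uses only the sparsity of minors. Lemmas~\ref{lem:thin} and~\ref{lem:drop}, however, rely on the planar embedding.

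\end{document}
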